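\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\N{\mathbb N}
\def\M{\mathcal M_c^+(\R^d)}
\def\ld{\underline d}
\def\ud{\overline d}
\def\ot{\overline\tau}

\begin{document}
\title{A characterization of the multifractal spectra of measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which functions are multifractal spectra of finite, compactly supported Borel measures on $\R^d$. Let $\tau$ be an $L^q$-spectrum. A function $f$ is the lower Hausdorff spectrum of a measure with $L^q$-spectrum $\tau$ if and only if $f\le\tau^*$, the sets $\{f>s\}$ are analytic, and $f$ either has a fixed point or is finite at uncountably many points of $[\tau'(1^+),\tau'(1^-)]$. The local dimension of the measure can be required to exist at every point of its support.

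More generally, we characterize the quadruples formed by the lower and upper $L^q$-spectra and by the Hausdorff and packing dimensions of the sets of points with given lower and upper local dimensions. We do so both for arbitrary measures and for homogeneous ones. As an application, we characterize the singularity spectra of continuous functions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main statements}

\subsection{Prescribing the spectra of a measure}
Let $\M$ be the set of non-zero finite Borel measures on $\R^d$ with compact support, and let $B(x,r)$ denote a closed ball. For $\mu\in\M$ and $x\in\supp\mu$, write $\ld(\mu,x)$ and $\ud(\mu,x)$ for the lower and upper limits of $\log\mu(B(x,r))/\log r$ as $r\to0^+$. For $(\alpha,\beta)$ in $\Delta=\{0\le\alpha\le\beta\le\infty\}$, put
\[
E(\mu,\alpha,\beta)=\{x\in\supp\mu:\ \ld(\mu,x)=\alpha,\ \ud(\mu,x)=\beta\}.
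\]
Let $F^H_\mu(\alpha,\beta)$ and $F^P_\mu(\alpha,\beta)$ be the Hausdorff and packing dimensions of this set, with $\dim\emptyset=-\infty$. The \emph{Hausdorff} and \emph{packing spectra} are $f^H_\mu(\alpha)=F^H_\mu(\alpha,\alpha)$ and $f^P_\mu(\alpha)=F^P_\mu(\alpha,\alpha)$. The \emph{lower Hausdorff spectrum} is
\[
\underline f^H_\mu(\alpha)=\dim_H\underline E(\mu,\alpha),\qquad \underline E(\mu,\alpha)=\{x\in\supp\mu:\ \ld(\mu,x)=\alpha\}.
\]
The measure is \emph{exact dimensional}, with dimension $D$, if $\ld=\ud=D$ holds $\mu$-almost everywhere.

For $q\in\R$, let $S_\mu(q,r)$ be the supremum of $\sum_i\mu(B(x_i,r))^q$ over all families of disjoint balls centered on $\supp\mu$. Set $T_\mu(q,r)=\log S_\mu(q,r)/\log r$. The \emph{$L^q$-spectrum} and the \emph{upper $L^q$-spectrum} are
\[
\tau_\mu(q)=\liminf_{r\to0^+}T_\mu(q,r),\qquad \ot_\mu(q)=\limsup_{r\to0^+}T_\mu(q,r).
\]
We write $\dom f=\{f>-\infty\}$, and we agree that $0\cdot(\pm\infty)=0$. For $\alpha\in[0,\infty]$ let $\tau^*(\alpha)=\inf\{q\alpha-\tau(q):q\in\dom\tau\}$.

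Let $\mathcal T(d)$ be the set of functions $\tau:\R\to\R\cup\{-\infty\}$ such that $\tau(1)=0$, $\tau(0)\ge-d$ and
\begin{equation}\label{T}
\tau(sp+tq)\ge s\tau(p)+t\tau(q)\qquad(p,q\in\R,\ s,t\ge0,\ s+t\ge1).
\end{equation}
This is another description of the class of concave functions in \cite[Proposition 1.1]{Ba}, and it contains every $\tau_\mu$. For $\tau\in\mathcal T(d)$, the domain of $\tau^*$ is a closed interval $[\alpha_-,\alpha_+]\subset[0,\infty]$.

Following \cite{BuSe}, we call $\mu$ \emph{homogeneously multifractal} (HM) if $\dim_H(U\cap\underline E(\mu,\alpha))=\underline f^H_\mu(\alpha)$ for all $\alpha$ and all open sets $U$ meeting $\supp\mu$. We call $\mu$ \emph{homogeneous} if, for all such $U$, the four functions $\tau_\mu,\ot_\mu,F^H_\mu,F^P_\mu$ are unchanged when $\supp\mu$ is replaced by $U\cap\supp\mu$ in their definitions. In \cite{Ba} homogeneity is expressed by restricting $\mu$ to closed balls. The two points of view differ only at the boundary of the ball.

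The inverse problem is to decide which functions occur as spectra. Buczolich and Seuret \cite{BuSe} realized suprema of countably many step functions, for $d=1$ and exponents at most $1$, and asked for a characterization. Barral \cite{Ba} proved that each $\tau\in\mathcal T(d)$ is the $L^q$-spectrum of an exact dimensional (HM) measure with $\underline f^H_\mu=f^H_\mu=\tau^*$. He also realized as $\underline f^H_\mu$ every upper semi-continuous $f$ that has a closed domain and a fixed point and satisfies $f(\alpha)\le\alpha$. His method gives $f^H_\mu=f$ only when $f$ is concave or is the identity on its domain. Barral and Seuret \cite{BaSe} later obtained fully supported measures with prescribed $\tau_\mu$ and $\underline f^H_\mu=\tau_\mu^*$, when $\tau_\mu(0)=-d$. Schmeling and Seuret \cite{SS} showed that a spectrum may have no fixed point. Non-concave Hausdorff spectra were prescribed for Choquet capacities in \cite{LV}. The survey \cite{Se} lists the characterization of spectra as open, and we know of no later solution.

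The right regularity condition turns out to be the following. A function $f$ on a Polish space is \emph{upper semianalytic} if $\{f>s\}$ is an analytic (Suslin) set for every real $s$. Every Borel function has this property.

\begin{thm}\label{A}
Let $\tau\in\mathcal T(d)$ and $f:[0,\infty]\to[0,d]\cup\{-\infty\}$. There exists $\mu\in\M$ with $\tau_\mu=\tau$ and $\underline f^H_\mu=f$ if and only if
\begin{enumerate}
\item[(i)] $f$ is upper semianalytic and $f\le\tau^*$;
\item[(ii)] $f$ has a fixed point, or $\dom f\cap[\tau'(1^+),\tau'(1^-)]$ is uncountable.
\end{enumerate}
Suppose that these conditions hold.
\begin{enumerate}
\item One can choose $\mu$ so that its local dimension exists at every point of its support, and $f^H_\mu=f^P_\mu=f$.
\item One can choose $\mu$ homogeneous if and only if $\alpha_-\in\dom f$. It can then be taken homogeneous and (HM), with $f^H_\mu=f^P_\mu=f$.
\item In (1) and (2), $\mu$ can be taken exact dimensional with dimension $D$ if and only if $f(D)=D$.
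\end{enumerate}
\end{thm}

The case $f=\tau^*$ is \cite[Theorem 1.1]{Ba}. Leaving $\tau$ free, we obtain the definitive form of \cite[Theorem 1.2]{Ba}.

\begin{thm}\label{B}
Let $f:[0,\infty]\to[0,d]\cup\{-\infty\}$.
\begin{enumerate}
\item One has $f=f^H_\mu$ for some $\mu\in\M$ if and only if $f$ is upper semianalytic and $f(\alpha)\le\alpha$ for all $\alpha$. The measure can be taken homogeneous.
\item One has $f=\underline f^H_\mu$ for some $\mu\in\M$ if and only if, in addition, $f$ has a fixed point or $\dom f\cap[0,d]$ is uncountable. The measure can be taken (HM) if and only if, moreover, $\dom f$ has a least element. With or without (HM), it can be taken exact dimensional with dimension $D$ if and only if $f(D)=D$.
\end{enumerate}
\end{thm}

For instance, a spectrum need not be a Borel function. Also, a lower Hausdorff spectrum can vanish identically on $[d/3,d/2]$ and be $-\infty$ elsewhere.

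Let us describe the construction. At step $k$, a cube receives a few families of subcubes, all about $2^k$ times smaller. A family labeled $(a,c)$ has about $2^{kc}$ members, and each of them gets a fraction of about $2^{-ka}$ of the mass. As in \cite{Ba}, a family with $a=c$ absorbs the surplus mass, and two regimes alternate over long periods to separate Hausdorff from packing dimensions.

In \cite{Ba} every cube can use every exponent at the next step, so exponents mix along a point. This is the source of the semi-continuity and concavity assumptions there. We prevent mixing by giving each cube a \emph{state}. The region under the graph of $f$ is represented as the set of limits along the branches of a binary tree. A point either follows one branch forever or leaves the tree for good. The $L^q$-spectrum is produced separately, by excursions which are long enough to dominate the moment sums but which all terminate, so that they affect no local dimension. Finally, homogeneity is obtained by adding small copies of the construction, an idea taken from \cite{BuSe}.

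\subsection{The general statement, and comments}
Call $(\tau,\ot)$ \emph{admissible} if $\tau\in\mathcal T(d)$, $\ot:\R\to\R\cup\{-\infty\}$, $\tau\le\ot$, $\ot(1)=0$ and
\begin{equation}\label{Tbar}
\ot(sp+tq)\ge s\tau(p)+t\ot(q)\qquad(p,q\in\R,\ s,t\ge0,\ s+t\ge1).
\end{equation}
The function $\ot$ need not be concave. To such a pair we attach two functions on $\Delta$:
\begin{align*}
\Phi_H(\alpha,\beta)&=\min\Big\{\tau^*(\alpha),\ \tau^*(\beta),\ \inf_{q\in\dom\ot}\big(\max(q\alpha,q\beta)-\ot(q)\big)\Big\},\\
\Phi_P(\alpha,\beta)&=\max\{\tau^*(a):\alpha\le a\le\beta\}.
\end{align*}
We also let $\Lambda$ be the compact set of those $(\alpha,\beta)\in\Delta\cap[0,d]^2$ such that, for all $q\in\R$,
\[
\tau(q)\le\min\big((q-1)\alpha,(q-1)\beta\big),\qquad \ot(q)\le\max\big((q-1)\alpha,(q-1)\beta\big).
\]

\begin{thm}\label{main}
Let $\tau,\ot:\R\to\R\cup\{-\infty\}$ and $F,G:\Delta\to[0,d]\cup\{-\infty\}$. There exists $\mu\in\M$ with
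\[
(\tau_\mu,\ot_\mu,F^H_\mu,F^P_\mu)=(\tau,\ot,F,G)
\]
if and only if the following conditions hold.
\begin{enumerate}
\item[(a)] The pair $(\tau,\ot)$ is admissible.
\item[(b)] $F$ and $G$ are upper semianalytic and have the same domain, and $F\le G$, $F\le\Phi_H$, $G\le\Phi_P$.
\item[(c)] Either $(F(y),G(y))=y$ for some $y\in\Lambda$, or $\Lambda\cap\dom F$ is uncountable.
\end{enumerate}
The measure can be taken homogeneous if and only if, in addition,
\begin{enumerate}
\item[(d)] $G(\alpha_-,\alpha_+)=-\tau(0)$.
\end{enumerate}
In both cases $\mu$ can be taken non-atomic. If $y$ is as in \textup{(c)}, it can moreover be taken such that $(\ld,\ud)=y$ holds $\mu$-almost everywhere.
\end{thm}

\begin{cor}\label{C}
\begin{enumerate}
\item The pairs $(\tau_\mu,\ot_\mu)$, $\mu\in\M$, are exactly the admissible pairs.
\item Let $(\tau,\ot)$ be admissible and $f,g:[0,\infty]\to[0,d]\cup\{-\infty\}$. The quadruple $(\tau,\ot,f,g)$ equals $(\tau_\mu,\ot_\mu,f^H_\mu,f^P_\mu)$ for an exact dimensional $\mu$ of dimension $D$ if and only if $f$ and $g$ are upper semianalytic with the same domain, $f\le g$, $f\le\ot^*$, $g\le\tau^*$ and $f(D)=D$. The measure can be taken homogeneous.
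\end{enumerate}
\end{cor}

\begin{rem}
In \cite[Theorem 1.4 and Corollary 1.2]{Ba}, $\ot$ is concave, and the dimensions of the sets $E(\mu,\alpha,\beta)$ are the extremal ones: $F=\Phi_H$, and $G=\Phi_P$ on $\dom F$. The upper bounds in (b) are essentially known \cite{Ol,LN,Ba}. The content of Theorem~\ref{main} is that nothing else constrains the spectra, apart from measurability and the need to carry the mass somewhere.
\end{rem}

The measures above live on Cantor sets. Full support can be achieved when $f(d)=d$.

\begin{thm}\label{full}
Let $f:[0,\infty]\to[0,d]\cup\{-\infty\}$ be upper semianalytic, with $f(\alpha)\le\alpha$ for all $\alpha$ and $f(d)=d$. Then $f=\underline f^H_\mu$ for a non-atomic measure $\mu$ with support $[0,1]^d$. If $\dom f\cap[0,d]$ is a closed interval, $\mu$ can be taken (HM).
\end{thm}

For $d=1$ the last condition is necessary, by the Darboux theorem of \cite{BuSe}. The equality $f(d)=d$ is automatic for a fully supported measure whose exponents are at most $d$. So Theorem~\ref{full} gives the complete answer in the range studied in \cite{BuSe}. We do not characterize the spectra of fully supported measures with $f(d)<d$, nor do we prescribe $\tau_\mu$ in Theorem~\ref{full}.

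\subsection{Application to continuous functions}
For a continuous $u:\R^d\to\R$, let $h_u(x)\in[0,\infty]$ be its pointwise H\"older exponent at $x$. Its \emph{singularity spectrum} is $\alpha\mapsto\dim_H\{h_u=\alpha\}$. We say that $u$ is (HM) if this spectrum is the same in every non-empty open set. Classes of spectra were realized in \cite{Ja1,BuSe,Ba} and, with $h_u$ continuous, in \cite{ES}. The next result answers the first two questions of \cite[Section 1]{Se} for continuous functions.

\begin{thm}\label{fun}
A function $f:[0,\infty]\to[0,d]\cup\{-\infty\}$ is the singularity spectrum of a continuous function on $\R^d$ if and only if it is upper semianalytic and either takes the value $d$ or has an uncountable domain. The function can be taken (HM) if and only if, in addition, $\dom f$ has a least element.
\end{thm}

\begin{proof}
By \cite{Ja2,DLM,An}, the exponents $h_u$ of continuous functions are exactly the maps $\R^d\to[0,\infty]$ that are lower limits of sequences of non-negative continuous functions.

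\emph{Necessity.} The spectrum is upper semianalytic by Lemma~\ref{sections}. If its domain is countable, some level set has positive Lebesgue measure. If $u$ is (HM) and $a=\inf\dom f$, then $\{h_u\le t\}$ is a dense $G_\delta$ for each $t>a$. So $a\in\dom f$, by Baire's theorem.

\emph{Sufficiency.} Say that a $[0,\infty]$-valued map is of class 1 if the preimages of open sets are $F_\sigma$. On a closed subset of $\R^d$, these maps are the pointwise limits of continuous functions \cite[24.10]{Ke}. Let $(V_j)_{j\ge1}$ be a base of non-empty open sets of $\R^d$.

There is a map $h_0:\R^d\to\dom f$ of class 1 with $\dim_H\{h_0=\alpha\}\le f(\alpha)$ for all $\alpha$. If $f$ takes the value $d$, a constant will do. Otherwise, compose the injection $x\mapsto(\mathbf 1_{V_j}(x))_j$ with an embedding of $\{0,1\}^\N$ in $\dom f$.

Put $\tilde f(0)=0$, $\tilde f=-\infty$ on $(0,d)$, and $\tilde f(\alpha+d)=f(\alpha)$. Apply Theorem~\ref{A}(1) to $\tilde f$ and to the function $\tau_0$ of Section~\ref{derive}. We get a measure whose support $K$ lies in the Cantor set $X$ of Section~\ref{space}, and whose local dimension $\delta$ exists on $K$. It is of class 1 by Lemma~\ref{cubes}. The set $Z=\{\delta>0\}=\{\delta\ge d\}$ is both $F_\sigma$ and $G_\delta$. Hence the map equal to $\delta-d$ on $Z$ and to $h_0$ elsewhere is of class 1, and its level sets have the dimensions $f(\alpha)$.

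Now let $a=\min\dom f$. We may assume $a<\infty$, since otherwise $u=0$ works. Choose recursively open balls $U_j\subset V_j$ of radius at most $2^{-j}$, and similar copies $K_j\subset U_j$ of $K$, with $U_j$ disjoint from $K_1,\dots,K_{j-1}$. The set $N=\limsup U_j$ has Hausdorff dimension $0$ and meets no $K_j$. Let $h$ be the transported function $\delta-d$ on each copy of $Z$, let $h=a$ on $N$, and let $h=h_0$ elsewhere. In every non-empty open set, $\{h=\alpha\}$ has dimension $f(\alpha)$. It remains to write $h$ as a lower limit.

The closed sets $C_m=\R^d\setminus\bigcup_{j>m}U_j$, $m\ge0$, increase to $\R^d\setminus N$, and $h$ is of class 1 on each of them. Choose continuous $g_{m,n}:C_m\to[a,\infty)$ that converge to $h$ as $n\to\infty$. By Tietze's theorem there is a continuous $g_n:\R^d\to[a,\infty)$ equal to $g_{0,n}$ on $C_0$, and to $g_{m,n}$ on $\{x\in C_m:\dist(x,C_{m-1})\ge1/n\}$ for $1\le m\le n$. Then $g_n\to h$ off $N$.

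Fix a continuous $\psi$ with $\mathbf 1_{[0,1]}\le\psi\le\mathbf 1_{[-1,2]}$. List in one sequence $(\chi_n)$ the functions $\psi(\dist(\cdot,C_m)^{-1}-i)$, $m,i\ge0$, extended by $0$ on $C_m$. On $N$ we have $\chi_n=1$ infinitely often, and off $N$ we have $\chi_n=0$ eventually. Thus $h=\liminf_n(\chi_na+(1-\chi_n)g_n)$.
\end{proof}

Section~\ref{prelim} gathers preliminary facts. The measures of Theorem~\ref{main} are built in Section~\ref{constr}, and in Section~\ref{homog} for the homogeneous case. Necessity is proved in Section~\ref{nec}, which does not depend on those two sections. The remaining statements are derived in Section~\ref{derive}.

\section{Notation and preliminary facts}\label{prelim}

\subsection{Dimensions and analytic sets}
We use the \emph{mass distribution principle} in the following form; see \cite[Propositions 2.3 and 10.1]{Fa} and \cite{Cu}. Let $E$ be a Borel set and $s\ge0$. For a finite measure $\nu$, put $\ld=\ud=\infty$ off $\supp\nu$.
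\begin{itemize}
\item If $\ld(\nu,\cdot)\le s$ on $E$, then $\dim_HE\le s$.
\item If $\ld(\nu,\cdot)\ge s$ on a subset of $E$ of positive $\nu$-measure, then $\dim_HE\ge s$.
\item If $\dim_HE>s$, some probability measure $\nu$ satisfies $\ld(\nu,\cdot)>s$ on a subset of $E$ of positive $\nu$-measure.
\end{itemize}
The same statements hold for $\ud$ and $\dim_P$.

The non-empty analytic sets are the continuous images of $\N^\N$. Analytic sets are stable under countable unions and intersections, and under Borel images and preimages. An uncountable analytic set contains a Cantor set \cite[Section 14 and 29.1]{Ke}. The next lemma is of a known type; compare \cite{MM}.

\begin{lem}\label{sections}
Let $\Psi$ be a Borel map from a Borel set $K\subset\R^d$ to a Polish space. Then $y\mapsto\dim_H\Psi^{-1}(y)$ and $y\mapsto\dim_P\Psi^{-1}(y)$ are upper semianalytic.
\end{lem}
\begin{proof}
For $s<0$, the set where either function exceeds $s$ is $\Psi(K)$. Let $s\ge0$. The map $(\nu,x)\mapsto\ld(\nu,x)$ is Borel, where $\nu$ ranges over the Polish space of probability measures. By \cite[17.25]{Ke}, the set of pairs $(y,\nu)$ with
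\[
\nu\{x\in K:\Psi(x)=y,\ \ld(\nu,x)>s\}>0
\]
is Borel. Its projection is $\{y:\dim_H\Psi^{-1}(y)>s\}$. The argument for $\dim_P$ is the same.
\end{proof}

\begin{lem}\label{code}
Let $A$ be a non-empty analytic set. There is a map $\phi$ from finite binary words to $A$ such that $\phi(\xi_1\cdots\xi_k)$ converges to a point of $A$ for every $\xi\in\{0,1\}^\N$, and every point of $A$ is such a limit.
\end{lem}
\begin{proof}
Let $\Gamma:\N^\N\to A$ be continuous and onto, with $0\in\N$. Put
\[
\phi(0^{m_1}1\cdots0^{m_j}10^m)=\Gamma(m_1,\dots,m_j,0,0,\dots).
\]
If $\xi$ has finitely many ones, the sequence is eventually constant. If $\xi=0^{m_1}10^{m_2}1\cdots$, it tends to $\Gamma(m_1,m_2,\dots)$.
\end{proof}

\subsection{Admissible pairs}
\begin{lem}\label{adm}
For every $\mu\in\M$, the pair $(\tau_\mu,\ot_\mu)$ is admissible. For every admissible pair $(\tau,\ot)$:
\begin{enumerate}
\item each of $\tau$ and $\ot$ is non-decreasing, has domain $\R$ or $\R_+$, and is continuous at the non-zero points of its domain;
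\item for each $e\in\R$ there is $\theta_e\in\mathcal T(d)$ with $\tau\le\theta_e\le\ot$ and $\theta_e(e)=\ot(e)$.
\end{enumerate}
\end{lem}
\begin{proof}
Covering by grid cubes gives $S_\mu(0,r)\le Cr^{-d}$ and $C^{-1}\le S_\mu(1,r)\le C$, as well as a ball of radius $r$ centered on $\supp\mu$ with mass at least $r^d/C$. So $\tau_\mu(0)\ge-d$, $\tau_\mu(1)=\ot_\mu(1)=0$ and $\ot_\mu<\infty$. For $s+t\ge1$, H\"older's inequality $\sum x_i^sy_i^t\le(\sum x_i)^s(\sum y_i)^t$ gives
\[
T_\mu(sp+tq,r)\ge sT_\mu(p,r)+tT_\mu(q,r).
\]
This implies \eqref{T} and \eqref{Tbar}.

(1) Taking $p=t=1$ in \eqref{Tbar} shows that $\ot$ is non-decreasing. Taking $p=0$ and $s=\max(1-t,0)$ gives $\ot(tq)\ge t\ot(q)-d|1-t|$ for $t>0$. Apply this to $(q,t)$ and to $(tq,1/t)$ to obtain the other claims. The pair $(\tau,\tau)$ is admissible too.

(2) Put
\[
\theta_e(q)=\sup\{s\tau(p)+t\ot(e):\ s,t\ge0,\ s+t\ge1,\ sp+te=q\}.
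\]
Then $\tau\le\theta_e\le\ot$ and $\theta_e(e)=\ot(e)$. Combine two competitors $(s_i,t_i,p_i)$, $i=1,2$, with coefficients $s,t\ge0$ such that $s+t\ge1$. By concavity of $\tau$, the result is at most the value of a competitor with weights $ss_1+ts_2$ and $st_1+tt_2$, whose sum is at least $1$. Hence $\theta_e$ satisfies \eqref{T}.
\end{proof}

By (1), identities and inequalities between such functions need only be checked on $\Q$. For $\theta\in\mathcal T(d)$ let
\[
L(\theta)=\{(a,c)\in[0,\infty]\times[0,\infty):\ qa-c\ge\theta(q)\text{ for all }q\}=\{0\le c\le\theta^*(a)\}.
\]
Taking $q=0$ and $q=1$ shows that $c\le\min(a,d)$ on $L(\theta)$. The function $\theta^*$ is upper semi-continuous on $[0,\infty]$, being an infimum of continuous functions.

\begin{lem}\label{dual}
Let $\theta\in\mathcal T(d)$. For each $q$ there is $(a,c)\in L(\theta)$ with $qa-c=\theta(q)$. In particular $\max\theta^*=-\theta(0)$. Moreover $\dom\theta^*=\{\theta^*\ge0\}$ is the interval whose left and right endpoints are the limits of $\theta(q)/q$ at $+\infty$ and $-\infty$.
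\end{lem}
\begin{proof}
If $q$ is interior to $\dom\theta$, let $p\mapsto pa-c$ be a supporting line at $q$. Then $a\ge0$, and $2qa-c\ge\theta(2q)\ge2\theta(q)$ gives $c\ge0$. Otherwise $\dom\theta=\R_+$ and $q\le0$, and we take $(a,c)=(\infty,-\theta(0))$.

Since $\theta(tq)\ge t\theta(q)$ for $t\ge1$, the inequality $\theta^*(a)<0$ forces $\theta^*(a)=-\infty$. For the same reason $\theta(q)/q$ is non-decreasing on each open half-line. The last claim follows.
\end{proof}

\subsection{An ambient Cantor set}\label{space}
For $k\ge1$ put
\[
n_k=\tfrac12k(k+1),\qquad \rho_k=2^{-n_k-4k},\qquad \mathcal A_k=\{0,1,2,3\}\times\{1,\dots,2^{dk+1}\},
\]
and let $n_0=0$, $\rho_0=1$. A \emph{word} of length $k$ is an element of $\mathcal A_1\times\dots\times\mathcal A_k$. A cube of side $\rho_{k-1}$ contains $2^{d(k+3)}\ge\#\mathcal A_k$ closed cubes of side $\rho_k$ at mutual distances at least $\rho_k$. Starting from $[0,1]^d$, we thus obtain nested cubes $I_w$ indexed by words. The cubes of \emph{level} $k=|w|$ have side $\rho_k$ and are at mutual distances at least $\rho_k$.

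Let $X=\bigcap_k\bigcup_{|w|=k}I_w$. This is a Cantor set of Lebesgue measure zero. For $x\in X$, let $I_k(x)$ be the cube of level $k$ containing $x$. A measure \emph{charges} a cube $I_w$, or the word $w$, if it gives $I_w$ positive mass. For a measure $\mu$ on $X$ put
\[
Z_k(\mu,q)=\sum_{|w|=k,\ \mu(I_w)>0}\mu(I_w)^q,\qquad T_k(\mu,q)=-\frac{\log_2Z_k(\mu,q)}{n_k}.
\]

\begin{lem}\label{cubes}
Let $\mu\in\M$ be carried by $X$. For $x\in\supp\mu$, the numbers $\ld(\mu,x)$ and $\ud(\mu,x)$ are the lower and upper limits of $-\log_2\mu(I_k(x))/n_k$. The numbers $\tau_\mu(q)$ and $\ot_\mu(q)$ are the lower and upper limits of $T_k(\mu,q)$.
\end{lem}
\begin{proof}
Let $\rho_{k+1}/3<r\le\rho_k/3$ with $k$ large. Then $\log_2(1/r)\sim n_k\sim n_{k+2}$. For $x\in X$ we have $I_{k+2}(x)\subset B(x,r)$ and $B(x,r)\cap X\subset I_k(x)$. This gives the first claim.

Disjoint balls of radius $r$ centered on $X$ have their centers in distinct cubes of level $k+2$. Balls centered in distinct cubes of level $k$ are disjoint. Put $M=\#\mathcal A_{k+1}\#\mathcal A_{k+2}=2^{O(k)}$. We obtain
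\begin{align*}
M^{-q}Z_k(\mu,q)&\le S_\mu(q,r)\le MZ_k(\mu,q)&&(q\ge0),\\
Z_k(\mu,q)&\le S_\mu(q,r)\le Z_{k+2}(\mu,q)&&(q<0).
\end{align*}
For the lower bounds, center one ball in the heaviest subcube of level $k+2$ of each charged cube of level $k$. The second claim follows.
\end{proof}

\section{Prescription of the spectra: sufficiency in Theorem~\ref{main}}\label{constr}
Assume (a), (b) and (c).

\subsection{Profiles and labels}
Let $\mathcal E=\Q\cup\{\star\}$. Fix a sequence $(e_k)_{k\ge1}$ in $\mathcal E$ such that, for each $e\in\mathcal E$, the set
\[
\mathcal K_e=\{k:\ e_i=e\text{ for all }\sqrt k<i\le k\}
\]
is infinite. For example, make $e_k$ constant on each interval $(2^{2^m},2^{2^{m+1}}]$, and use each value on infinitely many intervals. Fix also a sequence $(q_j)_{j\ge1}$ of rationals in which each rational occurs with bounded gaps. For example, enumerate $\Q$ and let $q_j$ be the term whose index is the $2$-adic valuation of $j$.

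For a real sequence $y_i=O(i)$, put $\langle y\rangle_k=n_k^{-1}\sum_{i\le k}iy_i$. The terms with $i\le\sqrt k$ contribute $O(k^{-1/2})$. This gives the following \emph{averaging principle}.
\begin{itemize}
\item The limit points of $\langle y\rangle_k$ lie between the lower and upper limits of $y_i$.
\item The limit points of $\langle y\rangle_k$ along $\mathcal K_e$ lie between the lower and upper limits of $y_i$ along $\{i:e_i=e\}$.
\end{itemize}

Put $L_\star=L(\tau)$, and $L_e=\{(a,c)\in L(\tau):ea-c\ge\ot(e)\}$ for $e\in\Q$. A \emph{profile} is a map $\lambda$ on $\mathcal E$ with $\lambda(e)\in L_e$ for all $e$. Its \emph{label at step $k$} is
\[
(\min(a,d+k),\,c),\qquad\text{where }(a,c)=\lambda(e_k).
\]
Every label $(a,c)$ satisfies $0\le c\le\min(a,d)$ and $a\le\alpha_+$. For each $q\in\Q$ there is $k(q)$ such that every label $(a,c)$ at a step $k\ge k(q)$ satisfies
\begin{equation}\label{label}
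qa-c\ge\tau(q),\qquad\text{and}\qquad qa-c\ge\ot(q)\ \text{ if }e_k=q.
\end{equation}
Indeed, the truncation does not decrease $qa$ when $q\le0$. When $q>0$, we have $q(d+k)-d\ge\ot(q)$ for large $k$.

We use three kinds of profiles.

\smallskip
\emph{Profiles creating the level sets.} Let
\[
A=\{(\alpha,\beta,s,t):\ (\alpha,\beta)\in\Delta,\ 0\le s\le F(\alpha,\beta),\ s\le t\le G(\alpha,\beta)\}.
\]
This set is non-empty by (c). It is analytic, because $s\le F(y)$ means that for every rational $p$ we have $s\le p$ or $F(y)>p$, and likewise for $G$. Let $\phi$ be given by Lemma~\ref{code}.

For $z=(\alpha,\beta,s,t)\in A$, choose $a\in[\alpha,\beta]$ maximizing $\tau^*$, and put
\[
\lambda_z(e)=(\alpha,s)\ \ (e<0),\qquad \lambda_z(e)=(\beta,s)\ \ (e\ge0),\qquad \lambda_z(\star)=(a,t).
\]
This is a profile because $s\le\Phi_H(\alpha,\beta)$ and $t\le\Phi_P(\alpha,\beta)$.

\smallskip
\emph{Profiles carrying the mass.} For $y=(\alpha,\beta)\in\Lambda$, put $\kappa_y(e)=(\beta,\beta)$ if $e$ is a rational greater than $1$, and $\kappa_y(e)=(\alpha,\alpha)$ otherwise. This is a profile by the definition of $\Lambda$.

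Fix a continuous map $Y:X\to\Lambda\cap\dom F$ as follows. In the first case of (c), $Y$ is the constant $y$. In the second case, $Y$ is injective; this is possible because an uncountable analytic set contains a Cantor set. For each word $v$, fix a point $x_v\in I_v\cap X$.

\smallskip
\emph{Profiles creating the $L^q$-spectra.} Let $\theta_\star=\tau$, and for $e\in\Q$ take $\theta_e$ from Lemma~\ref{adm}. Then $L(\theta_e)\subset L_e$. For $q\in\Q$, Lemma~\ref{dual} gives a profile $\pi_q$ such that
\begin{equation}\label{pi}
\pi_q(e)=(a,c)\quad\text{satisfies}\quad qa-c=\theta_e(q)\le\ot(q).
\end{equation}

\subsection{Construction of the measure}
Fix a word $w$ of length $\ell\ge0$. We build a probability measure $\mu_w$ on $I_w\cap X$. The empty word suffices in this section, and the other words are used in Section~\ref{homog}.

We define recursively a tree of \emph{retained} words, each with a \emph{state}. The states are two symbols $\mathsf h$ and $\mathsf g$, the finite binary words $\eta$, and symbols $\mathsf t_j$ for $j\ge1$. The root is $w$, with state $\mathsf h$. At step $k>\ell$, each retained word $v$ of length $k-1$ has an ordered list of $b\le3$ successor states:
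\[
\begin{array}{c|l}
\text{state of }v&\text{successor states}\\\hline
\mathsf h&\mathsf h,\ \text{the empty binary word},\ \mathsf t_k\\
\eta&\mathsf g,\ \eta0,\ \eta1\\
\mathsf t_j&\mathsf g,\ \text{and also }\mathsf t_j\text{ if }k\le j^2\\
\mathsf g&\mathsf g
\end{array}
\]
A successor $\mathsf g$ or $\mathsf h$ is given the profile $\kappa_{Y(x_v)}$. A successor $\eta$ is given $\lambda_{\phi(\eta)}$, and a successor $\mathsf t_j$ is given $\pi_{q_j}$. Let $(a^i,c^i)$ be the label at step $k$ of the profile of the $i$-th successor, and put $N_i=\lfloor2^{kc^i}\rfloor+1$. The retained children of $v$ are the words
\[
v'=v(i,p),\qquad 1\le i\le b,\quad 1\le p\le N_i.
\]
Such a child has the $i$-th successor state. Letters with first coordinate $0$ are never used.

Define $\mu_w$ and an auxiliary measure $\nu_w$ by $\mu_w(I_w)=\nu_w(I_w)=1$ and
\[
\frac{\mu_w(I_{v'})}{\mu_w(I_v)}=\frac{2^{-ka^i}}{W},\qquad \frac{\nu_w(I_{v'})}{\nu_w(I_v)}=\frac1{bN_i},\qquad\text{where }W=\sum_{i\le b}N_i2^{-ka^i}.
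\]
We have $2^{kc^i}\le N_i\le2^{kc^i+1}$ and $c^i\le a^i$. The first successor is always $\mathsf g$ or $\mathsf h$, so $c^1=a^1$. Hence $1\le W\le6$. The two measures have the same support $K_w$. They are non-atomic, since $N_i\ge2$.

For $x\in K_w$, let $(a_k(x),c_k(x))$ be the label used at step $k$ along $x$, and let it be $(0,0)$ for $k\le\ell$. Then
\begin{equation}\label{mass}
2^{-3k}\le\frac{\mu_w(I_k(x))}{2^{-n_k\langle a(x)\rangle_k}}\le1,\qquad
2^{-3k}\le\frac{\nu_w(I_k(x))}{2^{-n_k\langle c(x)\rangle_k}}\le1.
\end{equation}

\subsection{Local dimensions and level sets}
\begin{pro}\label{levels}
One has $F^H_{\mu_w}=F$ and $F^P_{\mu_w}=G$. Moreover $(\ld(\mu_w,x),\ud(\mu_w,x))=Y(x)$ for $\mu_w$-almost every $x$.
\end{pro}
\begin{proof}
By Lemma~\ref{cubes} and \eqref{mass}, the quadruple
\[
Q(x)=\big(\ld(\mu_w,x),\ud(\mu_w,x),\ld(\nu_w,x),\ud(\nu_w,x)\big)
\]
consists of the lower and upper limits of $\langle a(x)\rangle_k$ and of $\langle c(x)\rangle_k$. A state $\mathsf t_j$ lasts for finitely many steps only and leads to $\mathsf g$. So there are just two types of points in $K_w$.

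\emph{Type 1: the state is eventually $\mathsf g$, or always $\mathsf h$.} For large $k$ the profile at step $k$ is $\kappa_{y_k}$, where $y_k=(\alpha_k,\beta_k)$ tends to $Y(x)=(\alpha,\beta)$. Thus $a_k=c_k\in\{\alpha_k,\beta_k\}$. This number is $\alpha_k$ when $e_k=0$, and $\beta_k$ when $e_k=2$. By the averaging principle, $Q(x)=(\alpha,\beta,\alpha,\beta)$.

\emph{Type 2: the states eventually run through the prefixes of some $\xi\in\{0,1\}^\N$.} For large $k$ the profile at step $k$ is $\lambda_{z_k}$, where $z_k$ tends to $z=(\alpha,\beta,s,t)\in A$. The limit points of $a_k$ lie in $[\alpha,\beta]$, and those of $c_k$ lie in $[s,t]$. Along $\{e_k=-1\}$ we have $(a_k,c_k)\to(\alpha,s)$. Along $\{e_k=1\}$ we have $a_k\to\beta$, and along $\{e_k=\star\}$ we have $c_k\to t$. Hence $Q(x)=z$.

In particular $E(\mu_w,\alpha,\beta)$ is empty unless $(\alpha,\beta)\in\dom F$. Let $(\alpha,\beta)\in\dom F$. The points of type 2 in $E(\mu_w,\alpha,\beta)$ satisfy
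\[
\ld(\nu_w,x)\le F(\alpha,\beta),\qquad \ud(\nu_w,x)\le G(\alpha,\beta).
\]
If $Y$ is constant, the points of type 1 satisfy the same inequalities, by the choice of $y$. If $Y$ is injective, the set contains at most one point of type 1. The mass distribution principle gives $F^H_{\mu_w}\le F$ and $F^P_{\mu_w}\le G$.

For the reverse inequalities, choose $\xi$ such that $\phi(\xi_1\cdots\xi_k)$ tends to $(\alpha,\beta,F(\alpha,\beta),G(\alpha,\beta))$. Consider the compact set of points whose states after the root are the successive prefixes of $\xi$. It is contained in $E(\mu_w,\alpha,\beta)$. Distribute a unit mass on it by splitting equally among the available children at each step. This measure satisfies the estimate given for $\nu_w$ in \eqref{mass}. So its lower and upper local dimensions are $F(\alpha,\beta)$ and $G(\alpha,\beta)$ everywhere on the set, and the mass distribution principle applies.

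Finally, a word with a binary state gives at least $1/6$ of its $\mu_w$-mass to children with state $\mathsf g$. So $\mu_w$-almost every point is of type 1.
\end{proof}

\subsection{The $L^q$-spectra}
\begin{pro}\label{moments}
Let $q\in\Q$.
\begin{enumerate}
\item If $q\in\dom\tau$, there is $C_q$, independent of $w$, such that
\[
Z_k(\mu_w,q)\le2^{-(n_k-n_\ell)\tau(q)+C_qk}\qquad(k\ge\ell).
\]
\item One has $\limsup_kT_k(\mu_w,q)\le\ot(q)$. The sequence $T_k(\mu_w,q)$ tends to $\ot(q)$ along $\mathcal K_q$, and to $\tau(q)$ along $\mathcal K_\star$.
\end{enumerate}
Consequently $\tau_{\mu_w}=\tau$ and $\ot_{\mu_w}=\ot$.
\end{pro}
\begin{proof}
Write $\mu_w(I)^q=\nu_w(I)\cdot\mu_w(I)^q/\nu_w(I)$ and sum over the charged cubes of level $k$. By \eqref{mass},
\[
Z_k(\mu_w,q)\le\max_{x\in K_w}2^{-n_k\langle qa(x)-c(x)\rangle_k+3(|q|+1)k}.
\]
Together with \eqref{label}, this gives (1), since the steps before $k(q)$ contribute a constant independent of $w$. It also gives $\liminf T_k(\mu_w,q)\ge\ot(q)$ along $\mathcal K_q$, since the labels at step $i$ are uniformly $O(i)$.

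For the opposite bounds let $k$ be large, and choose $j$ with $q_j=q$ and $\sqrt k<j\le\sqrt k+O(1)$. Consider the retained words of length $k$ whose states are $\mathsf h$ up to length $j-1$, and $\mathsf t_j$ from length $j$ on. They exist because $k\le j^2$. Let $(a_i,c_i)$ be the label of $\pi_q$ at step $i$. There are at least $2^{\sum_{i=j}^kic_i}$ such words. Each has mass $2^{-\sum_{i=j}^kia_i+O(k)}$, because the earlier labels are bounded by $d$ and $j^2=O(k)$. Therefore
\[
T_k(\mu_w,q)\le\frac1{n_k}\sum_{i=j}^ki\,(qa_i-c_i)+O(1/k).
\]
By \eqref{pi}, $qa_i-c_i$ is at most $\theta_{e_i}(q)$ if $q\ge0$, and at most $\max(\theta_{e_i}(q),q(d+i))$ if $q<0$. Hence $\limsup T_k(\mu_w,q)\le\ot(q)$. If $k\in\mathcal K_\star$, then $\theta_{e_i}=\tau$ for $j\le i\le k$, so $\limsup T_k(\mu_w,q)\le\tau(q)$ along $\mathcal K_\star$. This proves (2). The last assertion follows from Lemmas~\ref{cubes} and~\ref{adm}.
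\end{proof}

Propositions~\ref{levels} and~\ref{moments} prove the existence statement of Theorem~\ref{main}, except for homogeneity.

\section{Homogeneous measures}\label{homog}
Assume now (d) as well. We add countably many measures $\mu_w$ with small weights. The weights are tuned so that the new points of the support all fall in $E(\mu,\alpha_-,\alpha_+)$.

\subsection{Construction}
We choose recursively words $w_j$ of length $\ell_j$ and weights $m_j$, and we put
\[
\sigma_j=m_j\mu_{w_j},\qquad \Sigma_j=\sigma_0+\dots+\sigma_j.
\]
Let $w_0$ be the empty word and $m_0=1$. Let $(u_j)_{j\ge1}$ be a sequence in which every word occurs infinitely often. At stage $j\ge1$, choose an integer $k_j>\max(\ell_{j-1},|u_j|)$ and a number $b_j$ with the following properties.
\begin{enumerate}
\item[(H1)] There is $k\in(\ell_{j-1},k_j)$ with $T_k(\Sigma_{j-1},q_j)\ge\ot(q_j)-1/j$.
\item[(H2)] $b_j=\alpha_++1/j$ if $\alpha_+<\infty$, and $b_j\ge d+j$ otherwise. The number $m_j=2^{-n_{k_j}b_j}$ satisfies $m_j\le2^{-j}\sigma_i(I)$ whenever $i<j$ and $I$ is a cube of level $k_j$ charged by $\sigma_i$.
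\end{enumerate}
Put $b_{j,k}=n_{k_j}b_j/n_k$, so that $m_j=2^{-n_kb_{j,k}}$ for every $k$. Let $\ell_j$ be the least $k$ with $b_{j,k}\le\alpha_-+1/(2j)$. Since $\alpha_-\le\min(\alpha_+,d)$, we have $\ell_j>k_j$. Choose a word $v_j$ of length $k_j$ charged by $\Sigma_{j-1}$, extending $u_j$ if $\Sigma_{j-1}$ charges $u_j$. Let $w_j$ be $v_j$ followed by $\ell_j-k_j$ letters $(0,1)$.

For $i<j$, the words charged by $\sigma_i$ have no letter $(0,1)$ beyond position $\ell_i$. Therefore
\begin{equation}\label{disj}
\sigma_i\text{ and }\sigma_j\text{ charge no common cube of level greater than }k_j\qquad(i<j).
\end{equation}

These choices are possible. By \eqref{disj}, $Z_k(\Sigma_{j-1},q)=\sum_{i<j}m_i^qZ_k(\mu_{w_i},q)$ for $k>\ell_{j-1}$. So (H1) holds for large $k_j$, by Proposition~\ref{moments}(2). If $\alpha_+=\infty$, (H2) holds for large $b_j$. If $\alpha_+<\infty$, \eqref{mass} gives $\sigma_i(I)\ge m_i2^{-n_k\alpha_+-3k}$ for the charged cubes of level $k$, so (H2) holds for large $k_j$.

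Since $n_{k+1}\sim n_k$, we have
\begin{equation}\label{ends}
b_{j,k_j+1}\to\alpha_+\quad\text{and}\quad b_{j,\ell_j}\to\alpha_-\qquad(j\to\infty).
\end{equation}

Let $\mu=\sum_{j\ge0}\sigma_j$. It is finite and non-atomic. For a cube $I$ of level $k$ charged by $\mu$, let $j(I)$ be the least $j$ with $\sigma_j(I)>0$. We claim that
\begin{equation}\label{first}
j(I)=0\ \text{ or }\ k_{j(I)}<k,\qquad\text{and}\qquad \sigma_{j(I)}(I)\le\mu(I)\le2\sigma_{j(I)}(I).
\end{equation}
Indeed, if $j\ge1$, $\sigma_j(I)>0$ and $k\le k_j$, then $I$ contains $I_{v_j}$ and is already charged by $\Sigma_{j-1}$. This gives the first part. Next, if $j>j(I)$ and $\sigma_j(I)>0$, then $k\le k_j$ by \eqref{disj}. So $m_j\le2^{-j}\sigma_{j(I)}(I)$ by (H2), and summing over $j$ gives the second part.

By \eqref{disj}, $j(I)=j$ for every cube of level $k>k_j$ charged by $\sigma_j$, where we put $k_0=0$. Also, by the choice of the words $v_j$, every open set meeting $\supp\mu$ contains some $I_{w_j}$.

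\subsection{The $L^q$-spectra of $\mu$}
Let $q\in\Q\cap\dom\tau$ and $\epsilon>0$. We have $q\alpha_\pm\ge\tau(q)$, and $b_{j,k}$ decreases with $k$. By \eqref{ends}, for large $j$ we get $qb_{j,k}\ge\tau(q)-\epsilon$ for all $k_j<k\le\ell_j$. For these $k$ we have $Z_k(\sigma_j,q)=m_j^q$. For $k>\ell_j$ we use Proposition~\ref{moments}(1). Thus, for large $j$,
\[
Z_k(\sigma_j,q)\le2^{-n_k(\tau(q)-\epsilon)+C_qk}\qquad(k>k_j).
\]
The finitely many other indices $j$ satisfy the same bound for large $k$. By \eqref{first},
\[
Z_k(\mu,q)\le2^{|q|}\sum_{j:\,k_j<k}Z_k(\sigma_j,q),
\]
and this sum has at most $k$ terms. Hence $\tau_\mu(q)\ge\tau(q)$.

At the level $k$ given by (H1), \eqref{first} shows that $\Sigma_{j-1}(I)\le\mu(I)\le2\Sigma_{j-1}(I)$ for all cubes $I$. So
\[
T_k(\mu,q_j)\ge\ot(q_j)-1/j-|q_j|/n_k.
\]
Each rational occurs infinitely often among the $q_j$. Thus $\tau_\mu\ge\tau$ and $\ot_\mu\ge\ot$ on $\Q$, and hence on $\R$.

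Now let $U$ be an open set containing $I_{w_j}$, and let $\mu'$ be the restriction of $\mu$ to $I_{w_j}$. Write $\tau_{\mu,U}$ and $\ot_{\mu,U}$ for the spectra computed with balls centered in $U\cap\supp\mu$. Small balls centered on $\supp\mu'$ have the same mass for $\mu$ and for $\mu'$. By \eqref{first}, $Z_k(\mu',q)\ge2^{-|q|}Z_k(\sigma_j,q)$ for $k\ge\ell_j$. Therefore
\[
\tau\le\tau_\mu\le\tau_{\mu,U}\le\tau_{\mu'}\le\tau_{\sigma_j}=\tau,
\]
and the same chain holds for the upper spectra.

\subsection{The level sets of $\mu$}
By \eqref{first}, $\mu$ and $\mu_{w_j}$ have the same local dimensions on $K_{w_j}$. The sets $K_{w_j}$ carry $\mu$, so $(\ld,\ud)=Y$ holds $\mu$-almost everywhere.

Let $x$ belong to $N=\supp\mu\setminus\bigcup_jK_{w_j}$. The sequence $j(I_k(x))$ is non-decreasing and unbounded. Let $j\ge1$ be a value that it takes, at some level $k$. We claim that $x\in I_{w_j}$. This is clear if $k\ge\ell_j$. If $k<\ell_j$, then $j(I_{\ell_j}(x))\le j$ by \eqref{first}, because $k_{j+1}>\ell_j$. So $j(I_{\ell_j}(x))=j$, and the claim follows.

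Hence $x\in I_{w_j}$ for infinitely many $j$. For these $j$,
\[
m_j\le\mu(I_k(x))\le2m_j\qquad(k_j<k\le\ell_j).
\]
By \eqref{ends}, $\ld(\mu,x)\le\alpha_-$ and $\ud(\mu,x)\ge\alpha_+$. Since $\tau_\mu=\tau$, Proposition~\ref{upper} below shows that both are equalities. Thus $N\subset E(\mu,\alpha_-,\alpha_+)$.

As $N\subset\limsup_jI_{w_j}$ and $\ell_j\ge j$, we have $\dim_HN\le0$. Also $\dim_PN\le\overline\dim_B\supp\mu=-\tau(0)$. By (d), these bounds are at most $F(\alpha_-,\alpha_+)$ and $G(\alpha_-,\alpha_+)$ respectively. Proposition~\ref{levels} and countable stability of dimensions now give $F^H_\mu=F$ and $F^P_\mu=G$. The same equalities hold in every open set meeting $\supp\mu$, since such a set contains some $K_{w_j}$. So $\mu$ is homogeneous.

\section{Necessity of the conditions in Theorem~\ref{main}}\label{nec}
Let $\mu\in\M$, $\tau=\tau_\mu$ and $\ot=\ot_\mu$. Condition (a) is part of Lemma~\ref{adm}. The next proposition is a form of classical estimates \cite{Ol,LN,Ng,Ba}. We include a proof that needs no doubling assumption.

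\begin{pro}\label{upper}
There is a finite measure $\nu$ such that, for all $(\alpha,\beta)\in\Delta$ and $x\in E(\mu,\alpha,\beta)$,
\[
0\le\ld(\nu,x)\le\Phi_H(\alpha,\beta),\qquad \ud(\nu,x)\le\Phi_P(\alpha,\beta).
\]
In particular $\alpha_-\le\ld(\mu,x)\le\ud(\mu,x)\le\alpha_+$ on $\supp\mu$. Moreover $(\ld(\mu,x),\ud(\mu,x))\in\Lambda$ for $\mu$-almost every $x$.
\end{pro}
\begin{proof}
By a diagonal choice, take $r_n\in(2^{-n-1},2^{-n}]$ such that $\limsup_nT_\mu(q,r_n)=\ot(q)$ for all $q\in\Q$.

Fix $q\in\Q$ and $n$. The function $\varphi(x)=\mu(B(x,r_n))^q$ is bounded on $\supp\mu$. Select $x_1,x_2,\dots$ in $\supp\mu$ as follows. Among the points at distance more than $2r_n$ from all previous ones, pick one where $\varphi$ is at least half of its supremum over those points. The process stops after finitely many steps, and the balls $B(x_i,r_n)$ are disjoint. So
\[
\nu_{q,n}=S_\mu(q,r_n)^{-1}\sum_i\varphi(x_i)\delta_{x_i}
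\]
has mass at most $1$. For $x\in\supp\mu$, the first $x_i$ within distance $2r_n$ of $x$ satisfies $\varphi(x_i)\ge\varphi(x)/2$.

Put $\nu=\sum_{q,n}\epsilon_qn^{-2}\nu_{q,n}$, with positive summable weights $\epsilon_q$. For $x\in\supp\mu$ let
\[
a_n=\frac{\log\mu(B(x,r_n))}{\log r_n},\qquad c_n=\frac{\log\nu(B(x,2r_n))}{\log r_n}.
\]
The lower and upper limits of these two sequences are the local dimensions of $\mu$ and of $\nu$ at $x$. By construction, for every $q\in\Q$,
\begin{equation}\label{key}
c_n\le qa_n-T_\mu(q,r_n)+o(1).
\end{equation}
Let $x\in E(\mu,\alpha,\beta)$. From \eqref{key} we get
\[
\liminf c_n\le\min(q\alpha,q\beta)-\tau(q),\qquad \liminf c_n\le\max(q\alpha,q\beta)-\ot(q),
\]
for rational $q$ in $\dom\tau$ and in $\dom\ot$ respectively. By Lemma~\ref{adm}(1), $\ld(\nu,x)\le\Phi_H(\alpha,\beta)$. Next, take a subsequence along which $c_n\to\ud(\nu,x)$ and $a_n\to a\in[\alpha,\beta]$. Then \eqref{key} gives $\ud(\nu,x)\le\tau^*(a)\le\Phi_P(\alpha,\beta)$.

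Finally, consider the set of $x\in\supp\mu$ with $\nu(B(x,2r_n))>n^2\mu(B(x,r_n))$. Cover it by balls of radius $r_n$ centered at a maximal $r_n$-separated subset. The doubled balls have bounded overlap, so this set has $\mu$-measure $O(n^{-2})$. By the Borel--Cantelli lemma, $a_n\le c_n+o(1)$ almost everywhere. Then \eqref{key} gives
\[
T_\mu(q,r_n)\le(q-1)a_n+o(1).
\]
The case $q=0$ shows that $\ud(\mu,x)\le d$. Taking lower and upper limits gives the inequalities that define $\Lambda$.
\end{proof}

Condition (b) follows from Proposition~\ref{upper}, the mass distribution principle and Lemma~\ref{sections}. If $\Lambda\cap\dom F^H_\mu$ is countable, then $E(\mu,\alpha,\beta)$ has positive measure for some $(\alpha,\beta)\in\Lambda$. The mass distribution principle, applied to $\mu$, shows that its Hausdorff and packing dimensions are $\alpha$ and $\beta$. This proves (c).

Now let $\mu$ be homogeneous. We use a Baire category argument, as in \cite[Section 3]{BuSe}. For $t>\alpha_-$ and $n\ge1$, consider the set
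\[
\{x\in\supp\mu:\ \mu(\operatorname{int}B(x,r))>r^t\text{ for some }r<1/n\}.
\]
It is relatively open in $\supp\mu$. It is also dense. Otherwise there is an open set $U$ meeting $\supp\mu$ such that $\mu(B(x,r))\le(2r)^t$ for $x\in U\cap\supp\mu$ and small $r$. Homogeneity then gives $\tau(q)\ge qt-d$ for $q>0$, which contradicts Lemma~\ref{dual}. In the same way, using $q<0$, the set
\[
\{x\in\supp\mu:\ \mu(B(x,r))<r^t\text{ for some }r<1/n\}
\]
is open and dense in $\supp\mu$ for $t<\alpha_+$. Hence $E(\mu,\alpha_-,\alpha_+)$ is residual in $\supp\mu$.

If countably many sets cover $E(\mu,\alpha_-,\alpha_+)$, the closure of one of them therefore contains a non-empty set $U\cap\supp\mu$ with $U$ open. The upper box dimension of $U\cap\supp\mu$ is $-\tau(0)$, by homogeneity. So $\dim_PE(\mu,\alpha_-,\alpha_+)=-\tau(0)$, which is (d). This completes the proof of Theorem~\ref{main}.

\section{Proofs of Theorems~\ref{A}, \ref{B} and~\ref{full}, and of Corollary~\ref{C}}\label{derive}
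We begin with three observations about an admissible pair.

First, the following are equivalent: $\alpha\in[\tau'(1^+),\tau'(1^-)]$; $\tau(q)\le(q-1)\alpha$ for all $q$; $\tau^*(\alpha)=\alpha$. Also $\Phi_H(\alpha,\alpha)=\ot^*(\alpha)$ and $\Phi_P(\alpha,\alpha)=\tau^*(\alpha)$ for all $\alpha$.

Second, $\Phi_P(\alpha_-,\alpha_+)=-\tau(0)$ and $\Phi_H(\alpha_-,\alpha_+)\ge0$. Indeed, by Lemmas~\ref{adm} and~\ref{dual}, $\ot(q)=qa-c$ for some $(a,c)\in L(\theta_q)\subset L(\tau)$. Suppose that (a)--(c) hold. If $(\alpha_-,\alpha_+)\notin\dom F$, we may therefore set $(F,G)=(0,-\tau(0))$ at this point, and then (a)--(d) hold. We call this \emph{completing} $(F,G)$. If $\alpha_-=\alpha_+=D$, no completion is needed, because (b) and (c) force $G(D,D)=D=\tau^*(D)=-\tau(0)$.

Third, for $a\in[0,d]$ define
\[
\tau_a(q)=\min\big(a(q-1),d(q-1)\big)\ \ (q\ge0),\qquad \tau_a(q)=-\infty\ \ (q<0).
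\]
Then $\tau_a\in\mathcal T(d)$ and $[\tau_a'(1^+),\tau_a'(1^-)]=[a,d]$. Moreover $\tau_a^*(\alpha)=\min(\alpha,d)$ on its domain $[a,\infty]$.

\subsection{Proof of Theorem~\ref{A}}
Let $\tau_\mu=\tau$ and $\underline f^H_\mu=f$. Lemma~\ref{sections} shows that $f$ is upper semianalytic. By Proposition~\ref{upper}, $\ld(\nu,\cdot)\le\tau^*(\alpha)$ on $\underline E(\mu,\alpha)$, so $f\le\tau^*$. By the same proposition, $\ld(\mu,\cdot)$ lies in $[\tau'(1^+),\tau'(1^-)]$ almost everywhere. If $\dom f$ meets this interval in a countable set, some $\underline E(\mu,\alpha)$ has positive measure, and then $f(\alpha)=\alpha$. The same argument gives $f(D)=D$ when $\mu$ is exact dimensional. If $\mu$ is homogeneous, (d) gives $\alpha_-\in\dom f$.

Conversely, assume (i) and (ii). Take $\ot=\tau$, let $F(\alpha,\alpha)=G(\alpha,\alpha)=f(\alpha)$, and let $F=G=-\infty$ off the diagonal. Conditions (a)--(c) hold by the first observation, and Theorem~\ref{main} gives (1).

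If $\alpha_-\in\dom f$, complete $(F,G)$ and take a homogeneous measure. Its level sets are those of the diagonal and, possibly, $E(\mu,\alpha_-,\alpha_+)$, which has Hausdorff dimension $0\le f(\alpha_-)$. So $\mu$ is (HM) and $\underline f^H_\mu=f$, which gives (2). For (3), take $y=(D,D)$ in Theorem~\ref{main}.

\subsection{Proof of Theorem~\ref{B}}
(1) Necessity follows from (b). For sufficiency take $\tau=\ot=\tau_0$. Let $F=G=f$ on the diagonal, let $(F,G)=(0,d)$ at the points $(0,d)$ and $(0,\infty)$, and let $F=G=-\infty$ elsewhere. Since $(0,d)\in\Lambda$, conditions (a)--(d) hold.

(2) The conditions on $f$ are necessary by Theorem~\ref{A}. They are sufficient by Theorem~\ref{A} applied to $\tau_a$, with $a=\inf\dom f$. It remains to see that $a\in\dom f$ when $\mu$ is (HM). For $t>a$, the set
\[
\{x\in\supp\mu:\ld(\mu,x)\le t\}=\bigcap_{n}\bigcup_{r<1/n}\{x\in\supp\mu:\mu(\operatorname{int}B(x,r))>r^{t+1/n}\}
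\]
is a dense $G_\delta$ in $\supp\mu$. By Baire's theorem, $\ld(\mu,x)=a$ for some $x$.

\subsection{Proof of Corollary~\ref{C}}
(1) Let $(\tau,\ot)$ be admissible, and put $y=(\alpha,\beta)=(\tau'(1^+),\tau'(1^-))$. For each $q$, the function $\theta_q$ lies above $\tau$ and vanishes at $1$. So it has a supporting line at $1$ with slope in $[\alpha,\beta]$. Hence
\[
\ot(q)=\theta_q(q)\le\max\big((q-1)\alpha,(q-1)\beta\big),
\]
and $y\in\Lambda$. The definition of $\Lambda$ gives $\Phi_H(y)\ge\alpha$ and $\Phi_P(y)\ge\beta$. Apply Theorem~\ref{main} with $(F,G)=y$ at $y$, and $F=G=-\infty$ elsewhere.

(2) Necessity follows from (b) and the mass distribution principle. Conversely, the assumptions give $g(D)=D$ and $\ot^*(D)\ge D$, so $(D,D)\in\Lambda$. Take $(F,G)=(f,g)$ on the diagonal and $-\infty$ elsewhere, complete this pair, and apply Theorem~\ref{main} with $y=(D,D)$.

\subsection{Proof of Theorem~\ref{full}}
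Let $a=\inf\dom f$. Let $\sigma$ be the non-atomic probability measure given by Theorem~\ref{A}(1) for $\tau_a$ and $f$. Its support $K\subset X$ is nowhere dense. The measure
\[
\sigma+e^{-1/\dist(x,K)}\mathbf 1_{[0,1]^d}(x)\,dx
\]
has the same lower local dimension as $\sigma$ on $K$, and local dimension $d$ on $[0,1]^d\setminus K$. This proves the first claim.

Now assume $[a,d]\subset\dom f$. Let $(V_j)_{j\ge1}$ be a base of non-empty open subsets of $(0,1)^d$, and put $r_0=1$. Choose recursively:
\begin{itemize}
\item a ball $B_j=B(x_j,r_j)\subset V_j$ with $r_j\le r_{j-1}/2$, on which $\psi_1\cdots\psi_{j-1}\ge r_j^{1/j}$;
\item a similar copy $\sigma_j$ of $\sigma$, of mass $1$ and ratio $s_j\le1$, whose support $K_j$ lies in the interior of $B_j'=B(x_j,8^{-j}r_j)$;
\item a continuous $\psi_j:\R^d\to[0,1]$, equal to $1$ off $B_j'$, vanishing exactly on $K_j$, and at most $e^{-1/\dist(\cdot,K_j)}$ near $K_j$.
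\end{itemize}
This is possible because $K_1\cup\dots\cup K_{j-1}$ is closed and nowhere dense. Put
\[
\mu=\Big(\prod_j\psi_j\Big)\mathbf 1_{[0,1]^d}\,dx+\sum_j2^{-j}s_j^de^{-1/r_j}\sigma_j.
\]
Its support is $[0,1]^d$. The set $N=\limsup B_j$ has Hausdorff dimension $0$ and meets no $K_j$.

Let $x\in[0,1]^d\setminus N$, and take $j_0\ge1$ with $x\notin B_j$ for $j>j_0$. If $j>j_0$ and $B(x,r)$ meets $B_j'$, then $r_j\le2r$. So the terms of index $j>j_0$ in the sum give $B(x,r)$ a mass at most $e^{-1/(2r)}$. The corresponding balls $B_j'$ fill at most a fraction $2^{-d-1}$ of $B(x,r)$. It follows that $\ld(\mu,x)=\ld(\sigma_i,x)$ if $x\in K_i$, and $\ld(\mu,x)=d$ if $x$ lies in no $K_i$.

Let $x\in N$. The balls $B_i'$, $i\ge j$, fill at most half of $B_j$. So for infinitely many $j$ we have
\[
\mu(B(x,2r_j))\ge\mu(B_j)\ge\tfrac12r_j^{1/j}\operatorname{vol}(B_j),
\]
and $\ld(\mu,x)\le d$. On the other hand, $\tau_\sigma(q)/q\to a$ as $q\to\infty$. So for $0\le b<a$ we have $\sigma(B(y,r))\le C_br^b$ for all $y$ and $r$. Summing over $j$ gives $\mu(B(x,r))=O(r^b)$. Thus $\ld(\mu,x)\in[a,d]\subset\dom f$.

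Therefore $\underline f^H_\mu\le f$. Every open set meeting $[0,1]^d$ contains some $K_j$, so the spectrum of $\mu$ in that set equals $f$.

\begin{thebibliography}{99}
\bibitem{An} P. Andersson, Characterization of pointwise H\"older regularity, \emph{Appl. Comput. Harmon. Anal.} 4 (1997), 429--443.
\bibitem{Ba} J. Barral, Inverse problems in multifractal analysis, arXiv:1311.3895 (whose numbering we use). Published as: Inverse problems in multifractal analysis of measures, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015), 1457--1510.
\bibitem{BaSe} J. Barral and S. Seuret, Besov spaces in multifractal environment and the Frisch--Parisi conjecture, arXiv:2007.00971.
\bibitem{BuSe} Z. Buczolich and S. Seuret, Measures and functions with prescribed homogeneous multifractal spectrum, \emph{J. Fractal Geom.} 1 (2014), 295--333.
\bibitem{Cu} C. D. Cutler, Strong and weak duality principles for fractal dimension in Euclidean space, \emph{Math. Proc. Cambridge Philos. Soc.} 118 (1995), 393--410.
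\bibitem{DLM} K. Daoudi, J. L\'evy V\'ehel and Y. Meyer, Construction of continuous functions with prescribed local regularity, \emph{Constr. Approx.} 14 (1998), 349--385.
\bibitem{ES} C. Esser and S. Seuret, Prescription of Hausdorff dimension of level sets for H\"older continuous functions, arXiv:2612.26981.
\bibitem{Fa} K. Falconer, \emph{Techniques in Fractal Geometry}, Wiley, 1997.
\bibitem{Ja1} S. Jaffard, Construction de fonctions multifractales ayant un spectre de singularit\'es prescrit, \emph{C. R. Acad. Sci. Paris S\'er. I} 315 (1992), 19--24.
\bibitem{Ja2} S. Jaffard, Functions with prescribed H\"older exponent, \emph{Appl. Comput. Harmon. Anal.} 2 (1995), 400--401.
\bibitem{Ke} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.
\bibitem{LN} K.-S. Lau and S.-M. Ngai, Multifractal measures and a weak separation condition, \emph{Adv. Math.} 141 (1999), 45--96.
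\bibitem{LV} J. L\'evy V\'ehel and R. Vojak, Multifractal analysis of Choquet capacities, \emph{Adv. in Appl. Math.} 20 (1998), 1--43.
\bibitem{MM} P. Mattila and R. D. Mauldin, Measure and dimension functions: measurability and densities, \emph{Math. Proc. Cambridge Philos. Soc.} 121 (1997), 81--100.
\bibitem{Ng} S.-M. Ngai, A dimension result arising from the $L^q$-spectrum of a measure, \emph{Proc. Amer. Math. Soc.} 125 (1997), 2943--2951.
\bibitem{Ol} L. Olsen, A multifractal formalism, \emph{Adv. Math.} 116 (1995), 82--196.
\bibitem{SS} J. Schmeling and S. Seuret, On measures resisting multifractal analysis, arXiv:1302.2433.
\bibitem{Se} S. Seuret, A survey on prescription of multifractal behavior, arXiv:2001.11834.
\end{thebibliography}
\end{document}
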